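# Colored MOY calculus and knot Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every $k\ge1$, the reduced $\Lambda^k$-colored HOMFLY-PT homology of a knot is the second page of a spectral sequence converging to its knot Floer homology, with the Alexander grading multiplied by $k$. We also construct a spectral sequence from reduced $\Lambda^k$-colored $\mathfrak{sl}_N$ homology to knot Floer homology for every $N>k$. The main tool is a logarithmic closure of the bimodule of an MOY graph. It has the same homology as the usual closure on plane graphs, but it makes the complex of a crossing independent of the color.

## 1. Introduction

### 1.1. Main results

The calculus of Murakami, Ohtsuki and Yamada [MOY] computes the colored $\mathfrak{sl}_N$ polynomials from plane graphs with colored edges. Bao and Wu [BW] found the version of this calculus that belongs to the Alexander polynomial. There the color of a knot only rescales the variable: a knot $K$ colored by $k$ has invariant $\Delta_K(t^k)/[k]$, up to a power of $t$.

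The $\mathfrak{sl}_N$ and HOMFLY-PT calculi have been categorified for all colors [Wu, MSV, WW], and after categorification the color matters a great deal. The reduced colored HOMFLY-PT homology of a nontrivial knot has dimension at least $3^k$ [We]. We ask what the categorified colored calculus becomes in the Alexander case. The answer is knot Floer homology, for every color.

All homology groups have rational coefficients. Let $\overline H^k(K)$ and $\overline H^k_N(K)$ be the reduced HOMFLY-PT and $\mathfrak{sl}_N$ homologies of $K$ colored by $\Lambda^k$. Section 2.3 recalls their definitions and two gradings: the quantum grading $\alpha$ that survives the Alexander specialization, and a homological grading $\chi$. We write $A$ and $\mu$ for the Alexander and Maslov gradings of $\widehat{HFK}(K)$.

**Theorem 1.1.** *For every knot $K$ and every $k\geq1$ there is a spectral sequence with $E_2=\overline H^k(K)$ that converges to $\widehat{HFK}(K)$. Its differentials preserve $\alpha$ and lower $\chi$ by one. On the limit,*
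$$\alpha=kA,\qquad \chi=\mu-2A.$$

Our second result concerns finite rank.

**Theorem 1.2.** *For every knot $K$ and all $N>k\ge1$ there is a spectral sequence with $E_2=\overline H^k_N(K)$ that converges to $\widehat{HFK}(K)$. Its differentials lower the grading $N\chi+2\alpha$ by $N$. On the limit this grading is $N\mu-2(N-k)A$.*

An MOY graph in braid position has a bimodule, and Khovanov–Rozansky theory closes the graph by taking Hochschild homology $HH$. We close it in a different way. Each colored edge has a determinant variable, and we require the *ratio* of the top and bottom determinants of a strand to be $1$, instead of their difference to be $0$. We call the resulting homology $HL$.

**Theorem 1.3.** *On bimodules of plane MOY graphs in braid position, with arbitrary positive colorings, there is an isomorphism $HH_j\cong HL_j$. It lowers the internal degree by $j$ and is natural for all bimodule maps.*

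Thus the two closures obey the same categorified MOY relations. They differ at the chain level, and this becomes visible once there are crossings. In Theorem 4.3 we show that, under the logarithmic closure, the $(k+1)$-term complex of a colored crossing can be replaced by the two-term complex of an uncolored crossing in the determinant variables.

### 1.2. Relation with existing results

- For $k=1$, the relation between HOMFLY-PT and knot Floer homology was conjectured by Dunfield, Gukov and Rasmussen [DGR]. Beliakova, Putyra, Robert and Wagner [BPRW] established it in the form of two successive spectral sequences. Dowlin conjectured the $\mathfrak{sl}_N$ version for $k=1$ [D2] and proved it for $N=2$ [D3]. Our main contribution is the case $k\ge2$.
- Colored analogues of the differentials of [DGR], including one for $\mathfrak{gl}(1|1)$, were proposed by Gorsky, Gukov and Stošić [GGS].
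- Wedrich's spectral sequences [We] reduce the color and hence give inequalities of total dimensions. They come from deformations and do not preserve the quantum grading, so they do not give the relation $\alpha=kA$.
- For colors $1$ and $2$, the two sides of Theorem 1.3 are the Tor groups that Manolescu conjectured to be isomorphic [Ma]. Dowlin showed that their graded dimensions agree [D1].
- The binomial relations of Section 3 are the non-local relations of Ozsváth and Szabó [OS], which Gilmore interpreted as ideal quotients [G2]. Twisting the closure is central to [BPRW]. The induction in Proposition 3.4 follows Rasmussen [Ra]. Section 5.3 uses dot-sliding homotopies in the spirit of [GHM].

The only input from Floer theory is the twisted cube of resolutions, quoted as Theorem 5.1.

### 1.3. Organization of the paper

Section 2 recalls the bimodules of MOY graphs and the colored homologies. Section 3 introduces the logarithmic closure and proves Theorem 1.3. Section 4 shows that a crossing does not depend on its color. Section 5 proves Theorems 1.1 and 1.2, and Section 6 gives some consequences.

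## 2. MOY graphs and colored homology

We work over a field $\Bbbk$ of characteristic zero. The shift $\{s\}$ raises the internal degree $\deg$ by $s$. The Koszul complex of a list $L$ acting on $M$ is denoted $\operatorname{Kos}(L;M)$.

### 2.1. Bimodules of MOY graphs

A *web* is a positively colored plane MOY graph in a horizontal strip, directed upward, with loose ends on the two boundary lines. An edge $e$ carries a monic polynomial $P_e(z)$ whose degree is the color of $e$. Its other coefficients are indeterminates, graded so that $P_e$ is homogeneous with $\deg z=1$. Put $U_e=P_e(0)$, and let $y_e$ be the list of the remaining indeterminates.

The ring $B_S$ of a web $S$ is generated by all these coefficients, subject to
$$\prod_{\text{in}}P_e=\prod_{\text{out}}P_e\qquad\text{at each vertex.}$$

Suppose that $S$ has colors $k_1,\dots,k_n$ at both ends, with polynomials $P_i$ at the bottom and $P_i'$ at the top. Let $R$ be the polynomial ring in the coefficients of the $P_i$. Then $B_S$ is an $R$-bimodule, free on either side. Stacking webs corresponds to tensor product, which we write as juxtaposition.

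Let $\mathrm{Sym}\subset R$ be generated by the coefficients of $\prod_i P_i$. Since $\prod P_i=\prod P_i'$ in $B_S$, it is a module over $\mathcal O=R\otimes_{\mathrm{Sym}}R$.

A *web bimodule* is a direct summand of a finite sum of shifts of the $B_S$. When all $k_i=1$, these are the Soergel bimodules [Wi]. That is, they are summands of sums of shifted products of the bimodules $B_i$ of a single four-valent vertex.

### 2.2. Crossings

Consider two strands of color $k$. Call the incoming edges $a,b$ and the outgoing edges $c,d$, each pair from left to right. Let $R_s$ be the bimodule with $P_c=P_b$ and $P_d=P_a$.

For $0\le r\le k$, let $W_r$ be the bimodule of the ladder web with monic polynomials $Q,X,Y$ of degrees $r,k-r,k-r$ and relations
$$P_a=QX,\qquad P_c=QY,\qquad XP_b=YP_d .$$
There is a ring map $W_r\to W_{r+1}[\rho]/(Q(\rho))$ given by
$$Q\mapsto Q/(z-\rho),\qquad X\mapsto(z-\rho)X,\qquad Y\mapsto(z-\rho)Y .\tag{2.1}$$
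Follow it by taking the coefficient of $\rho^r$ in the basis $1,\rho,\dots,\rho^r$. These maps form the *Rickard complex* of a positive crossing,
$$T=(W_0\to W_1\to\dots\to W_k).$$
We put $W_r$ in cohomological degree $r$. We shift the terms so that the differential has internal degree zero and $1\in W_0$ has degree $-k^2$.

We use the following standard facts; see [CR, WW, HRW].

1. $T$ has a homotopy inverse $T^{-1}$ whose terms are shifts of the $W_r$.
2. Up to homotopy and shift, Rickard complexes slide past vertices.
3. $T$ is isomorphic to the complex obtained by reflecting all the ladders from left to right.

**Lemma 2.1.** *The cohomology of $T$ is a copy of $R_s$ in degree $0$, generated by the resultant $\operatorname{Res}=\operatorname{Res}(P_a,P_c)\in W_0$.*

*Proof.* Merge $2k$ strands of color one into $a$ and $b$, and slide the crossing past the merges. This gives $k^2$ uncolored crossings, each quasi-isomorphic to a permutation bimodule. Merging is a faithfully flat extension, so $H(T)$ is a shift of $R_s$ in a single degree. At the generic point of $R_s$ the polynomials $P_a$ and $P_c$ are coprime, so only $W_0$ is nonzero there. Hence that degree is $0$.

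The kernel of the ring map $W_0\to W_1$ contains $\operatorname{Res}$ and does not contain $1$. The image of $\operatorname{Res}$ in $R_s$ is irreducible, so $\operatorname{Res}$ generates the kernel. ∎

For a braid word $\beta$, let $T_\beta$ be the product of the complexes $T^{\pm1}$. We write $h$ for its cohomological degree.

### 2.3. Colored homology

Let $V=\bigoplus_{i\ge2}R[z]/(P_i)$, a free $R$-module, and put $G=(P_i'-P_i)_{i\ge2}$. For a web bimodule $M$ let
$$C(M)=M\otimes_R\Lambda V^*,$$
with differential given by contraction with $G$. This is the Koszul complex of the coefficients of $G$. Its homology is $HH(M)$, and $j$ denotes the exterior degree. The full Hochschild complex includes $i=1$, and is $C(M)$ tensored with an exterior algebra.

A bar denotes reduction modulo the ideal $\mathfrak n$ generated by $U_1$ and $y_1$. Suppose that $K$ is the closure of a braid $\beta$ with $n$ strands and writhe $w$. With all strands colored by $k$, put
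$$\overline H^k(K)=H\big(\overline{HH}(T_\beta)\big).$$
This is the reduced colored HOMFLY-PT homology [MSV, WW, We]. We use the gradings
$$\alpha=j-\deg-\tfrac k2(w+n-1),\qquad\chi=j-h .$$

Identify $V^*$ with the span of the differentials of the coefficients of $P_2,\dots,P_n$. For $N\ge k$ put
$$\omega_N=\sum_x x^{N-k}P_1(x)\,dx\ \in V^*,$$
where $x$ runs over the roots of $P_1\cdots P_n$. This is an $R$-linear combination of the forms $dp_s$, where the $p_s$ are the power sums of all the roots.

Use $p_1,\dots,p_k$ and the coefficients of $P_2,\dots,P_n$ as coordinates on $R$. Expanding the identity $p_s(P')-p_s(P)=0$ in these coordinates gives a cycle in $C(\mathcal O)$. Combining these cycles, we get a cycle $\tilde\omega_N\in C(\mathcal O)$ that reduces to $\omega_N$ modulo $G$. Multiplication by it acts on $HH(M)$. Modulo $\mathfrak n$, this action is the usual $\mathfrak{sl}_N$ differential $dp_{N+1}/(N+1)$.

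The group $\overline H^k_N(K)$ is the homology of the complex
$$\operatorname{coker}\big(\omega_N:\overline{HH}_{(n-1)k-1}(T_\beta)\to\overline{HH}_{(n-1)k}(T_\beta)\big).\tag{2.2}$$
This is the Hochschild description of reduced colored $\mathfrak{sl}_N$ homology; see [Ra] for $k=1$ and [We] in general.

## 3. The logarithmic closure

### 3.1. Definition

Put $\delta=\prod U_i$ and $\delta'=\prod U_i'$. Let $M$ be a bimodule, free on the left, on which $\delta=\delta'$. The ratios $t_i=U_i'/U_i$ act invertibly on $M[\delta^{-1}]$, and $\prod t_i=1$.

**Definition 3.1.** Let $M^{\log}\subset M[\delta^{-1}]$ be the submodule generated by $M$ under all the $t_i^{\pm1}$. Put
$$G_i^{\log}=(P_i'-t_iP_i)/z .$$
Let $C^{\log}(M)=M^{\log}\otimes_R\Lambda V^*$, with differential given by contraction with $(G_i^{\log})_{i\ge2}$. Its homology is $HL(M)$.

All of these are additive functors of $M$. The generators of $V^*$ have degree one less in $C^{\log}$ than in $C$. The coefficients of $G_i^{\log}$ are obtained from the list $(t_i-1,\ y_i'-y_i)$ by an invertible triangular substitution.

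In $V$ we have $zG^{\log}=G$. So $\theta\mapsto\theta\circ z$, for $\theta\in V^*$, defines a degree-preserving chain map
$$\Phi:C(M)\to C^{\log}(M).$$
This map is not the isomorphism of Theorem 1.3.

### 3.2. A toric presentation

For a finite directed graph $\Gamma$, let $\Lambda(\Gamma)=H^1(\Gamma;\mathbb Z)$. This is the free abelian group on the edges, modulo the element $\partial v=\sum_{\rm out}e-\sum_{\rm in}e$ for each vertex $v$. Let $\Pi(\Gamma)$ be the submonoid generated by the edges.

**Lemma 3.2.**

(a) *An element $p$ lies in $\Pi(\Gamma)$ if and only if $\langle Z,p\rangle\ge0$ for every simple directed cycle $Z$. Hence $\Pi(\Gamma)$ is saturated and $\Bbbk[\Pi(\Gamma)]$ is Cohen–Macaulay.*

(b) *The kernel of $\Bbbk[U_e]\to\Bbbk[\Pi(\Gamma)]$ is generated by the binomials $\prod_{\mathrm{out}(W)}U_e-\prod_{\mathrm{in}(W)}U_e$, where $W$ runs over all sets of vertices.*

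*Proof.* If an integer weighting of the edges has no negative cycle, then lengths of shortest paths give an integer potential that makes all the weights nonnegative. Together with Hochster's theorem [Ho], this proves (a).

For (b), suppose that $p$ and $p+\sum f(v)\partial v$ are both nonnegative, with $f\ge0$. Add the coboundaries of the sets $\{f\ge r\}$ one at a time. On a given edge all increments have the same sign, so every intermediate vector is nonnegative. ∎

We need a class of bimodules slightly larger than the $B_S$. Call
$$B=\Bbbk[U_e,y]/(\text{vertex binomials},\ L)$$
*admissible* if the following conditions hold.

- The $e$ are the edges of an upward graph $\Gamma$ with $n$ loose ends on each side, and $y$ is a finite list of further variables containing the $y_i$ and $y_i'$.
- There is one binomial $\prod_{\rm out}U_e-\lambda_v\prod_{\rm in}U_e$ for each vertex, with $\lambda_v\in\Bbbk^\times$, and $L$ is a list of homogeneous elements.
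- The total number of relations is the number of variables minus $\dim R$.
- $B$ is finite over $R$ on either side, and $\delta=\delta'$ in $B$.

Such a ring is a complete intersection, so it is free over $R$ on either side. Each $B_S$ is admissible, with $L$ the non-constant coefficients of the vertex relations. Products of admissible bimodules are admissible.

Let $\mathcal A$ be the subring of $\Bbbk[U_e^{\pm1},y]/(\text{vertex binomials})$ generated by the $U_e$, $y$ and $t_i^{\pm1}$. Form $\overline\Gamma$ by joining the $i$-th top end to the $i$-th bottom end at a bivalent vertex.

After rescaling the $U_e$, we may assume that all $\lambda_v=1$. The monomials of $\mathcal A$ are then those whose class in $\Lambda(\overline\Gamma)$ lies in $\Pi(\overline\Gamma)$. Since $\Lambda(\overline\Gamma)$ is free,
$$\mathcal A\cong\Bbbk[\Pi(\overline\Gamma)][y]\otimes\Bbbk[\mathbb T].\tag{3.1}$$
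Here $\mathbb T$ is the lattice generated by the $t_i$. It has one relation for each component of $\overline\Gamma$, namely the product of the $t_i$ in that component.

**Proposition 3.3.** *The lists $L$ and $(L,\delta)$ are regular sequences on $\mathcal A$ at each of their zeros. Moreover $B^{\log}=\mathcal A/(L)$, and this ring is Cohen–Macaulay of dimension $\dim R$. The same holds if the top ends are numbered in any other order.*

*Proof.* Put $m=\dim R$. The domain $\mathcal A$ is Cohen–Macaulay of dimension $m+|L|$. Inverting $\delta$ inverts every $U_e$, so $(\mathcal A/L)[\delta^{-1}]=B[\delta^{-1}]$. This ring has dimension $m$.

A zero of $(L,\delta)$ is determined by a point of $\operatorname{Spec}B$ and the values of the $t_i$. The points of $\operatorname{Spec}B$ at which exactly $r\ge1$ of the bottom variables $U_i$ vanish form a set of dimension at most $m-r$. Over such a point, $t_i$ is determined whenever $U_i\ne0$. The other $r$ values $t_i$ have a prescribed product. So the zero set of $(L,\delta)$ has dimension at most $(m-r)+(r-1)=m-1$.

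This proves regularity. In particular $\mathcal A/(L)$ is Cohen–Macaulay and embeds in $B[\delta^{-1}]$. Its image is $B^{\log}$. The order of the top ends played no role. ∎

### 3.3. Freeness

**Proposition 3.4.** *For every web bimodule $M$, both $HH(M)$ and $HL(M)$ are finitely generated free $R$-modules.*

*Proof.* Finite generation holds because each $t_i$ acts as $1$ on $HL(M)$.

Modulo the $G_i$ with $i\ge2$ we have $P_1'=P_1$. Modulo the $G_i^{\log}$ with $i\ge2$ we also have $t_1=1$. So including $i=1$ in either complex only tensors it with an exterior algebra. We include it from now on, and call $M$ *good* if both complexes have free homology. This property passes to sums, shifts and summands.

For $M=B_S$, both complexes depend only on the closed web $\overline S$. The first is quasi-isomorphic to the Koszul complex of all the vertex relations of $\overline S$. By Proposition 3.3 and (3.1), the second is quasi-isomorphic to
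$$\operatorname{Kos}\big(L;\Bbbk[\Pi(\overline S)][y]\big)\otimes\Lambda(\Bbbk^{c}),\tag{3.2}$$
where $c$ is the number of components of $\overline S$.

Suppose first that all $k_i=1$. We show that $B_{i_1}\cdots B_{i_r}$ is good, by induction on $n$ and then on $\sum i_l$.

If a letter $i$ occurs twice with only smaller letters in between, then commuting distant letters produces $B_lB_l$ or $B_lB_{l-1}B_l$ for some $l$. (If $i-1$ occurs twice in between, pass to $i-1$.) The first is a sum of two shifts of $B_l$. The second is a summand of a sum of shifts of $B_{l-1}B_lB_{l-1}$ and $B_l$. Either replacement lowers $\sum i_l$.

We may therefore assume that the letter $n-1$ occurs at most once. Let $S'$ be obtained by deleting the last strand and this letter, and let $x$ be the variable of the last strand.

- If the letter does not occur, $\overline S$ is the union of $\overline S'$ and a circle.
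- If it occurs once, it is a four-valent vertex with a loop. In the first complex, its relations are $U_a-U_c$ and $x(U_a-U_c)$. In (3.2), we have $\Pi(\overline S)=\Pi(\overline S')\times\mathbb N$, and its linear relation is zero.

In every case the homology for $S$ is that for $S'$, tensored with $\Bbbk[x]$ and an exterior algebra on one generator. This completes the induction.

For general colors, split each closing edge of $\overline S$ into strands of color one and merge them again. Cutting the new closed web through these strands gives a Soergel bimodule. Cutting it just next to them gives a sum of shifts of $B_S$. The action of $\mathrm{Sym}$ on homology is the same at every cut. So both homologies of $B_S$ are free over $\mathrm{Sym}$. They are therefore maximal Cohen–Macaulay graded $R$-modules, and hence free. ∎

### 3.4. Proof of Theorem 1.3

Let $\widetilde R\supset R$ be the polynomial ring in the roots of the $P_i$, and let $\mathbb F$ be its fraction field. We extend scalars to $\widetilde R$, which is faithfully flat.

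The ring $\mathbb F\otimes_R\mathcal O$ is a product of copies of $\mathbb F$. They are indexed by the ways of distributing the roots among $P_1',\dots,P_n'$. Let $M_{\rm id}$ be the component of $\mathbb F\otimes M$ on which $P_i'=P_i$ for all $i$, and let $\operatorname{pr}$ be the projection onto it.

On every other component, some $G_i$ and $G_i^{\log}$ with $i\ge2$ are nonzero, so both complexes are acyclic. On $M_{\rm id}$ both differentials vanish. By Proposition 3.4, applying $\operatorname{pr}$ to cycles embeds both $HH(M)$ and $HL(M)$ as lattices in
$$M_{\rm id}\otimes\Lambda V^*.$$
These embeddings are natural in $M$. We claim that the two lattices are equal. This will prove the theorem, and the degree shift comes from the two gradings of $V^*$.

Both lattices are free, so it suffices to compare them at each height one prime $\mathfrak p$ of $\widetilde R$. The ring $\widetilde R_{\mathfrak p}\otimes\mathcal O$ is a product of local rings. Two distributions belong to the same factor exactly when their polynomials agree modulo $\mathfrak p$. Only the factor containing the identity distribution matters. Let $M_0$ be the corresponding summand of $M_{\mathfrak p}$.

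*Case 1: $\mathfrak p$ contains no difference of roots of two different $P_i$.* Then the identity is alone in its factor. On $M_0$ we have $P_i'=P_i$ and $t_i=1$. Both lattices equal $M_0\otimes\Lambda V^*$.

*Case 2: $\mathfrak p=(\epsilon)$, where $\epsilon=\tilde x-x$ for a root $x$ of $P_i$ and a root $\tilde x$ of $P_{i'}$, with $i\ne i'$.* The factor is $\widetilde R_{\mathfrak p}[s]/(s(s-\epsilon))$. In it, $P_i'$ has the root $x+s$ in place of $x$, and $P_{i'}'$ has the root $\tilde x-s$ in place of $\tilde x$.

Thus $G=sv$, where $v\in V$ has components $-P_i/(z-x)$ and $P_{i'}/(z-\tilde x)$. A component with index $1$ is omitted. The vector $v$ is unimodular, and
$$zv\equiv xv\pmod\epsilon .\tag{3.3}$$
Since $\delta$ is a unit at $\mathfrak p$, we have $M_0^{\log}=M_0$ and $G^{\log}=s\,z^{-1}v$.

For any unimodular $v$, the cycles of the differential $s\iota_v$ project onto the lattice
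$$\operatorname{pr}(M_0)\otimes\ker\iota_v+\operatorname{pr}(\ker s)\otimes\Lambda V^* .$$
We have $(s-\epsilon)M_0\subset\ker s$, so $\epsilon\operatorname{pr}(M_0)\subset\operatorname{pr}(\ker s)$. The lattice therefore depends only on the line spanned by $v$ modulo $\epsilon$. By (3.3), $v$ and $z^{-1}v$ span the same line. ∎

## 4. Crossings and their color

### 4.1. Uncolored crossings

Keep the notation of Section 2.2. For $\kappa\in\Bbbk^\times$, define bimodules on two strands of color $k$ by the relations
$$\begin{aligned}
B_\kappa:&\quad U_aU_b=U_cU_d,\qquad \kappa(U_a-U_d)+U_b-U_c=0,\\
R_\kappa:&\quad U_c=\kappa U_a,\qquad U_b=\kappa U_d,
\end{aligned}$$
together with $y_c=y_b$ and $y_d=y_a$ in both cases. These bimodules are admissible. Put
$$T_\kappa^+=(B_\kappa\to R_\kappa)\{-k\},\qquad T_\kappa^-=\big(R_\kappa\{k\}\xrightarrow{\,U_a-U_d\,}B_\kappa\big),$$
where the first map is the quotient map and $B_\kappa$ has cohomological degree $0$.

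After rescaling $U_a$ and $U_d$, these are the complexes of Section 2.2 for color one, written in the variables $U$. The variables $y$ simply follow the strands. In particular $T^-_{1/\kappa}$ is a homotopy inverse of $T_\kappa^+$.

In this section $\mathbf T$ denotes either $T$ or some $T_\kappa^+$. We identify $H^0(\mathbf T)$ with $R_s$ using the generator $\operatorname{Res}$ or $U_c-\kappa U_a$, respectively. In both cases the generator has degree $0$.

### 4.2. Blowing up a crossing

The terms of $\mathbf T$ are modules over the quadric
$$\mathcal Q=\Bbbk[U_a,U_b,U_c,U_d,y_a,y_b,y_c,y_d]/(U_aU_b-U_cU_d).$$
Its two small resolutions have fiber coordinates
$$u=U_c/U_a=U_b/U_d,\qquad u'=U_d/U_a=U_b/U_c .$$
Write $\mathbf T[f]$ for the subcomplex of $\mathbf T[\delta^{-1}]$ generated by $\mathbf T$ under $f$. The next lemma is the reason that the color disappears.

**Lemma 4.1.** *The complexes $\mathbf T[u]$, $\mathbf T[u^{-1}]$, $\mathbf T[u']$ and $\mathbf T[u'^{-1}]$ are exact in positive degrees. Inside $R_s[\delta^{-1}]$, their zeroth cohomology groups are respectively*
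$$U_a^{-1}R_s[u],\qquad U_b^{-1}R_s[u^{-1}],\qquad R_s,\qquad R_s .$$

*Proof.* It suffices to treat $T$, since $T_\kappa^+$ reduces to the case $k=1$. We show that $T[u]$ and $T[u']$ are isomorphic to $T$ itself.

*The chart $u$.* Put $\varphi_0=Y-X$ and $\psi_0=P_b-P_d$. These are arbitrary polynomials of degrees less than $k-r$ and $k$. The ring $W_r$ is generated by the coefficients of $Q,X,P_d,\varphi_0,\psi_0$, with the relation
$$X\psi_0=\varphi_0P_d .$$
Let $W_r'$ be a second copy of this ring, with $\varphi,\psi$ in place of $\varphi_0,\psi_0$.

In $W_r'$, the coefficient of $z^{k-1}$ in $\psi$ equals the coefficient of $z^{k-r-1}$ in $\varphi$, read as zero if $r=k$. Call it $1-u$. The formulas
$$Y=uX+z\varphi,\qquad P_b=uP_d+z\psi$$
define a ring map $W_r\to W_r'$. They give $U_c=uU_a$, and they determine $\varphi$ and $\psi$ in terms of $u$. So $W_r'$ is generated by $W_r$ and $u$, and the map becomes an isomorphism after inverting $\delta=uU_aU_d$.

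This element is a nonzerodivisor in $W_r'$. Indeed $U_a$ and $U_d$ are nonzerodivisors, and $u$ is $1$ minus an element of positive degree in the grading copied from $W_r$. Hence $W_r[u]=W_r'$.

The substitution (2.1) multiplies both $\varphi_0$ and $\varphi$ by $z-\rho$, and fixes $\psi_0$ and $\psi$. So the tautological isomorphisms $W_r\cong W_r'$ form an isomorphism of ungraded complexes $T\cong T[u]$.

Let $\operatorname{Nm}$ denote the product of the values of a polynomial at the roots of $P_a$. In $W_0$ we have $\operatorname{Res}=\operatorname{Nm}(\varphi_0)$. By Lemma 2.1, $T[u]$ is exact in positive degrees, and $H^0(T[u])$ is generated by $\operatorname{Nm}(\varphi)$. Finally,
$$\operatorname{Res}=\operatorname{Nm}(uP_a+z\varphi)=\pm U_a\operatorname{Nm}(\varphi).$$
This proves the first formula. The second follows by exchanging top and bottom, which preserves $T$ and inverts $u$.

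*The chart $u'$.* Now put $\varphi_0=P_d-P_a$ and $\psi_0=P_b-P_c$. The relation of $W_r$ becomes $X\psi_0=Y\varphi_0$. In a second copy of the ring, let $1-u'$ be the common coefficient of $z^{k-1}$ in $\varphi$ and $\psi$, and put
$$P_d=u'P_a+z\varphi,\qquad P_b=u'P_c+z\psi .$$
The same argument gives $T\cong T[u']$. This time the isomorphism fixes $P_a$ and $P_c$, and hence $\operatorname{Res}$. Since $u'=1$ on $R_s$, the third formula follows. The fourth follows by the left-right reflection, which inverts $u'$. ∎

### 4.3. Exchanging crossings

Let $F_1$ and $F_2$ be products of bimodules $W_r$, $B_\kappa$ and $R_\kappa$, placed on adjacent pairs among $n$ strands of color $k$. Place $\mathbf T$ on one such pair.

**Proposition 4.2.** *The complex $(F_1\mathbf TF_2)^{\log}$ has cohomology only in degree $0$. As a submodule of $(F_1R_sF_2)[\delta^{-1}]$, this cohomology is the same for $\mathbf T=T$ and for every $\mathbf T=T_\kappa^+$.*

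*Proof.* **Step 1: the contribution of the surroundings.** Replace the crossing by a four-valent vertex $v$ with the single relation $U_aU_b=U_cU_d$. Let $\mathcal A_0$ be the ring $\mathcal A$ of Section 3.2 for this diagram. Then $\mathcal A_0[\delta^{-1}]$ is free over $\mathcal Q[(U_aU_b)^{-1}]$ on a set of monomials $m$, and
$$\mathcal A_0=\bigoplus_m m\,I_m,$$
where each $I_m$ is a $\mathcal Q$-module spanned by monomials.

For a Laurent monomial in $U_a,\dots,U_d$, let $\nu_{ac}$ be the sum of the exponents of $U_a$ and $U_c$. Define $\nu_{ad},\nu_{bc},\nu_{bd}$ likewise. These functions are subject only to
$$\nu_{ac}+\nu_{bd}=\nu_{ad}+\nu_{bc}.$$
A simple directed cycle passes through $v$ at most once. So by Lemma 3.2(a), a nonzero $I_m$ is defined by four inequalities $\nu_\bullet\ge n_\bullet$, with $n_\bullet\in\mathbb Z\cup\{-\infty\}$.

The bounds $n_{ac}$ and $n_{bd}$ are finite, because each of the $n$ positions is followed by a directed cycle. After multiplication by a monomial, $I_m$ is therefore one of
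$$\mathcal Q[u],\quad\mathcal Q[u^{-1}],\quad\mathcal Q[u^{\pm1}],\quad(U_a,U_c)^\ell,\quad(U_a,U_d)^\ell\qquad(\ell\ge0).$$

**Step 2: each $I_m\mathbf T$ is exact in positive degrees, with $H^0$ independent of $\mathbf T$.** For the first three modules this is Lemma 4.1 and its localization at $u$.

Let $I=I_m$ be of the fourth kind, and let $M$ be a term of $\mathbf T$. We claim that the sequence
$$0\to IM\to I[u]M\oplus I[u^{-1}]M\to I[u^{\pm1}]M\to0\tag{4.1}$$
is exact. Only $I[u]M\cap I[u^{-1}]M=IM$ needs proof.

Let $\mathcal A$ be the ring of Section 3.2 for $F_1MF_2$. Let $\mathcal A_M$ be its subring generated by the variables of $M$, and let $L_M$ be the part of $L$ that belongs to $M$. We have $\mathcal A=\bigoplus m\,I_m\mathcal A_M$, and the monomials of $\mathcal A$ are the lattice points of a convex cone. It follows that
$$I[u]\mathcal A_M\cap I[u^{-1}]\mathcal A_M=I\mathcal A_M,\qquad I[u]\mathcal A_M+I[u^{-1}]\mathcal A_M=I[u^{\pm1}]\mathcal A_M.$$
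The last module is a monomial times $\mathcal A_M[u^{\pm1}]$. Proposition 3.3, applied to $M$ on two strands, gives $\mathcal A_M[u^{\pm1}]/(L_M)=M[u^{\pm1}]$.

Lift an element of $I[u]M\cap I[u^{-1}]M$ to each of $I[u]\mathcal A_M$ and $I[u^{-1}]\mathcal A_M$. The difference of the lifts lies in $(L_M)\,I[u^{\pm1}]\mathcal A_M$. By the second equality we can correct the lifts so that they agree. By the first they then lie in $I\mathcal A_M$. This proves the claim.

For $I=(U_a,U_c)^\ell$ we have $I[u]=U_a^\ell\mathcal Q[u]$ and $I[u^{-1}]=U_c^\ell\mathcal Q[u^{-1}]$. By (4.1) and Lemma 4.1, the cohomology of $I\mathbf T$ is that of
$$U_a^{\ell-1}R_s[u]\oplus U_b^{\ell-1}R_s[u^{-1}]\longrightarrow U_a^{\ell-1}R_s[u^{\pm1}].$$
The target is spanned, over the variables $y$, by the $U_a^iU_b^{i'}$ with $i+i'\ge\ell-1$. The two summands consist of those with $i'\ge0$ and with $i\ge0$. Since $\ell\geq0$, the map is onto. Its kernel does not depend on $\mathbf T$.

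For $I=(U_a,U_d)^\ell$, use $u'$ in place of $u$, and apply Proposition 3.3 with the two top ends exchanged. All three charts then have cohomology $U_a^\ell R_s$, and so does $I\mathbf T$.

**Step 3: imposing the remaining relations.** Write $\mathcal A_0M=\bigoplus m\,I_mM$. It is the quotient of $\mathcal A/(L_M)$ by its $\delta$-torsion. Let $L'\subset\mathcal A_0$ be the part of $L$ that belongs to $F_1$ and $F_2$.

By Proposition 3.3, the $\delta$-torsion vanishes at every zero of $L'$, since a regular sequence in a local ring may be permuted. Hence $\operatorname{Kos}(L';\mathcal A_0M)$ is a resolution of $(F_1MF_2)^{\log}$, naturally in $M$.

By Step 2, $\mathcal A_0\mathbf T$ is quasi-isomorphic to a module $\mathcal K=H^0(\mathcal A_0\mathbf T)$ that does not depend on $\mathbf T$. So $(F_1\mathbf TF_2)^{\log}$ is quasi-isomorphic to $\operatorname{Kos}(L';\mathcal K)$. The first complex lies in degrees $\ge0$ and the second in degrees $\le0$. The cohomology is therefore $\mathcal K/(L')$, in degree $0$. It is contained in the first term of $(F_1\mathbf TF_2)^{\log}$, so it equals the image of $\mathcal K$ in $(F_1R_sF_2)[\delta^{-1}]$. ∎

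**Theorem 4.3.** *Let $T_\beta'$ be obtained from $T_\beta$ by replacing the factor $T^{\pm1}$ of each crossing $v$ by $T^\pm_{\kappa_v}$, for arbitrary $\kappa_v\in\Bbbk^\times$. Then $T_\beta^{\log}$ and $(T'_\beta)^{\log}$ are quasi-isomorphic as complexes of graded $(R\otimes R)[t_i^{\pm1}]$-modules.*

*Proof.* The submodule in Proposition 4.2 is preserved by all bimodule maps of $F_1$ and $F_2$. So when $F_1$ and $F_2$ are bounded complexes with terms of the allowed kind, these submodules form a complex that maps quasi-isomorphically to both $(F_1TF_2)^{\log}$ and $(F_1T^+_\kappa F_2)^{\log}$. This exchanges a positive crossing.

For a negative crossing, recall that $(-)^{\log}$ preserves homotopy equivalences. Then
$$(F_1T^{-1}F_2)^{\log}\simeq(F_1T^{-1}T^+_{1/\kappa}T^-_\kappa F_2)^{\log}\simeq(F_1T^{-1}T\,T^-_\kappa F_2)^{\log}\simeq(F_1T^-_\kappa F_2)^{\log}.$$
Exchange the crossings one at a time. ∎

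## 5. The spectral sequences

### 5.1. The twisted cube

Cut the closure of $\beta$ along the closing arc of the first strand. Let $U_\star$ be the variable of the edge leaving the cut. Add bivalent *marks* to the diagram. Ozsváth and Szabó put one on each edge leaving a crossing, while [BPRW] put one on each closing arc. In either case every directed cycle meets a mark, and we will use nothing else about the placement.

A resolution $S$ replaces each crossing by a four-valent vertex or by two unmarked bivalent vertices. Let $\mathcal G(S)$ be the quotient of $\Bbbk[U_e]$ by the following elements:

- $U_\star$;
- $U_a+U_b-U_c-U_d$, for each four-valent vertex;
- $\tau^{|W|}\prod_{\mathrm{out}(W)}U_e-\prod_{\mathrm{in}(W)}U_e$, for each set $W$ of vertices, where $|W|$ is the number of marks in $W$.

Arrange these rings in a cube, using the maps and shifts of $T_1^\pm$ for $k=1$.

**Theorem 5.1** ([OS, Theorem 1.2], [BPRW, Theorem 5.11]). *Let $\Bbbk=\mathbb Q((q))$, and let $\tau$ be the appropriate nonzero power of $q$. The homology of this cube is $\widehat{HFK}(K)\otimes\Bbbk$. A class of cube degree $h$ and internal degree $e$ has*
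$$A=-e-\tfrac12(w+n-1),\qquad\mu=2A-h.$$

The integral version, from which this statement follows, is proved in [BPRW]. The equivalence of the different generating sets for the binomial relations is in [G1, §3].

### 5.2. Proof of Theorem 1.1

Define
$$\widehat C(\beta)=\operatorname{Kos}\big(U_1,y_1;\,C^{\log}(T_\beta)\big).$$
Let $\chi$ be the total Koszul degree minus $h$, and put $\alpha=-\deg-\frac k2(w+n-1)$.

Filter $\widehat C(\beta)$ by $h$. The filtration is finite. By Proposition 3.4 the first page is $\overline{HL}(T_\beta)$. By Theorem 1.3 this is isomorphic, as a complex, to $\overline{HH}(T_\beta)$, and the gradings agree with those of Section 2.3. Hence $E_2=\overline H^k(K)$. It remains to compute $H(\widehat C(\beta))$, and for this we may extend scalars to $\Bbbk=\mathbb Q((q))$.

In the twisted cube, rescale each $U_e$ by $\tau^{m(e)}$, where $m(e)$ is the number of marks that precede $e$ along the knot. The relations at the marks become equalities. The relations at a crossing become those of $B_\kappa$ or $R_\kappa$, with $\kappa=\tau^{m(b)-m(a)}$. The maps of the cube change only by scalars, which can be absorbed.

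Apply Theorem 4.3 with these values of $\kappa$. In $T_\beta'$ the variables $y$ follow the strands. Because $\beta$ closes to a knot, the elements $y_1$ and $y_i'-y_i$ for $i\ge2$ form a basis of linear forms in them. Their Koszul complex is therefore quasi-isomorphic to $\Bbbk$.

So $\widehat C(\beta)$ is quasi-isomorphic to a cube whose vertices are the complexes
$$\operatorname{Kos}\big(U_1,\,t_2-1,\dots,t_n-1;\ B^{\log}\big).\tag{5.1}$$
Here $B$ is the admissible bimodule of a resolution $S$, in the variables $U$ alone. We claim that (5.1) is a resolution of $\mathcal G(S)$.

Consider a common zero of the $n$ elements in (5.1), in the coordinates before rescaling. At each crossing, the outgoing values are a permutation of the incoming values. So the edges split into directed cycles and one path from the cut to the cut, along which the value changes only at the marks. The path starts with the value $U_\star=0$. Each cycle meets a mark and $\tau$ is not a root of unity, so the values on the cycles also vanish.

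Thus there is at most one common zero. By Proposition 3.3, $B^{\log}$ is Cohen–Macaulay of dimension $n$. Hence (5.1) has homology only in degree $0$.

If $S$ is disconnected, let $W$ be a component that avoids the cut. Its relation forces $\tau^{|W|}=1$, both in $\mathcal G(S)$ and in the homology of (5.1). So both vanish.

If $S$ is connected, rescale the edges of the cut-open graph so that all vertex binomials have constant $1$. By (3.1), setting $t_2=\dots=t_n=1$ in $\mathcal A$ gives $\Bbbk[\Pi(\overline S)]$. By Lemma 3.2(b), this is the quotient of $\Bbbk[U_e]$ by the binomials of vertex sets. Dividing further by $L$ and $U_1$ gives $\mathcal G(S)$. This proves the claim.

Therefore $\widehat C(\beta)$ is quasi-isomorphic to the twisted cube, with $\deg U_e=k$ in place of $1$. By Theorem 5.1,
$$H(\widehat C(\beta))\cong\widehat{HFK}(K),\qquad\alpha=kA,\qquad\chi=\mu-2A.\tag{5.2}$$
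This proves Theorem 1.1. ∎

### 5.3. Proof of Theorem 1.2

Let $D$ be the differential of $\widehat C(\beta)$. Let $\omega$ be multiplication by the cycle $\Phi(\tilde\omega_{N-1})$, which is defined because $N>k$. It raises $\chi$ by $1$ and lowers $\alpha$ by $N$. So $D+\omega$ is a differential that lowers $N\chi+2\alpha$ by $N$. We filter $(\widehat C(\beta),D+\omega)$ by $h$.

**The second page.** The map $\Phi$ sends $dx$ to $x\,dx$ for each root $x$. So on $M_{\rm id}\otimes\Lambda V^*$ the operator $\omega$ is multiplication by $\omega_N$. The isomorphism of Theorem 1.3 therefore identifies the two operators.

For a web bimodule $M$, the complex $(\overline{HH}(M),\omega_N)$ consists of free modules over $R/\mathfrak n$. Its length is $(n-1)k=\dim R/\mathfrak n$. Contractions with vectors of $V$ show that the coefficients of $\omega_N$ act null-homotopically.

Modulo $\mathfrak n$, these coefficients are, up to sign, the complete symmetric functions of degrees $N-k+1,\dots,N$ in the roots of each $P_i$ with $i\geq2$. They vanish together only at the origin. So the homology has finite length. By the acyclicity lemma [BH, §1.4], it is concentrated in the top exterior degree.

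A cycle of top exterior degree in $C^{\log}(M)$ is killed by $\omega$, so it is a cycle for the perturbed differential. This gives a natural map from $HL_{(n-1)k}(M)$ to the perturbed homology of $M$. Filter by internal degree, which gives a finite filtration in each value of $N\chi+2\alpha$. The concentration just proved shows that the map induces an isomorphism from the cokernel of $\omega_N$ on $\overline{HL}(M)$.

Hence the first page of the spectral sequence is the complex (2.2), and $E_2=\overline H_N^k(K)$.

**The limit.** Let $\operatorname{End}(T_\beta)$ be the dg algebra of all bimodule endomorphisms of $T_\beta$. Since $T_\beta$ is invertible, its cohomology is $R$, in degree $0$, acting on the left. It acts faithfully on $H(T_\beta)$, which is a permutation bimodule by Lemma 2.1. So each $P_i'$ is homotopic to the bottom polynomial of the same strand.

Consider the dg algebra
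$$\mathcal E=\operatorname{Kos}\big(U_1,y_1,G;\ \operatorname{End}(T_\beta)\big).$$
It acts on $\widehat C(\beta)$: endomorphisms act through the functor $(-)^{\log}$, and $V^*$ acts through $\Phi$. Because $\beta$ closes to a knot, $U_1$, $y_1$ and the coefficients of $G$ represent a system of polynomial generators of $R$. Hence $H(\mathcal E)=\Bbbk$, in degree $\chi=0$.

The operator $\omega$ comes from an odd cycle of $\mathcal E$ with square zero. Put $g_0=1$, and choose $g_r\in\mathcal E$ of degree $\chi=2r$ and internal degree $rN$ with
$$Dg_r=-\omega g_{r-1}.$$
This is possible by induction, since $\omega g_{r-1}$ is a cycle of positive degree.

As $\mathcal E$ is bounded in $\chi$, the sum $g=\sum g_r$ is finite and invertible. It preserves $N\chi+2\alpha$, and $(D+\omega)\,g=g\,D$ as operators on $\widehat C(\beta)$. So the perturbed homology is $H(\widehat C(\beta))$. By (5.2) this is $\widehat{HFK}(K)$, with
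$$N\chi+2\alpha=N\mu-2(N-k)A .$$
This proves Theorem 1.2. ∎

## 6. Properties and applications

Theorem 1.1 lifts the way in which the invariant of [BW] depends on the color of a knot to a statement about Poincaré polynomials.

**Corollary 6.1.** *For every knot $K$ and every $k$, there is a Laurent polynomial $f$ with nonnegative coefficients such that*
$$\sum_{\chi,\alpha}\dim\overline H^k_{\chi,\alpha}(K)\,s^\chi t^\alpha=\sum_{\mu,A}\dim\widehat{HFK}_\mu(K,A)\,s^{\mu-2A}t^{kA}+(1+s)f(s,t).$$
*In particular, $\overline H^k(K)$ is nonzero in the gradings $\alpha=\pm k\,g(K)$, where $g(K)$ is the Seifert genus. If it is one-dimensional in one of these gradings, then $K$ is fibered.*

*Proof.* The identity follows from Theorem 1.1. The other two statements follow because $\widehat{HFK}$ detects the genus [OS2] and fiberedness [Ni]. ∎

**Corollary 6.2.** *If $\overline H^k_{2k}(K)$ is supported in $r$ values of the grading $k\chi+\alpha$, then $\widehat{HFK}(K)$ is supported on at most $r$ diagonals $\mu-A=\mathrm{const}$.*

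*Proof.* For $N=2k$, the grading on the limit in Theorem 1.2 is $2k(\mu-A)$. ∎

**Example 6.3.** The group $\overline H^k$ of the right-handed trefoil has dimension at least $3^k$. For every $k$ exactly three classes survive, in the gradings
$$(\alpha,\chi)=(k,-2),\quad(0,-1),\quad(-k,0).$$

**Remark 6.4.** Theorem 1.3 holds for all colorings, and Theorem 4.3 holds for any braid whose strands have a common color. We have identified the limit with Floer homology only for knots, because Theorem 5.1 is a statement about knots. We expect the logarithmic closure of a general knotted MOY graph to compute a version of its Heegaard Floer homology, but we do not prove this. Nor do we claim that the pages after $E_2$ are independent of the braid.
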